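\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{BL}{Conjecture BL}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}

\title{Uniform Bounds for Isolated Points on Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A curve of genus $g$ over a number field of degree $d$ has only finitely many isolated points, meaning closed points that move neither in a pencil nor in a family indexed by an abelian variety of positive rank. We ask whether their number is bounded in terms of $g$ and $d$. We prove that it is, assuming the weak Bombieri--Lang conjecture. This extends the theorem of Caporaso, Harris, and Mazur from rational points to points of all degrees, with no hypothesis on the curve or its Jacobian. We also prove, unconditionally, that any such bound is at least exponential in $g$: for each $g\geq 3$, some curve of genus $g$ over $\Q$ has at least $\binom{2g+7}{g-1}$ isolated points.
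\end{abstract}

\maketitle

\section{Introduction}
Fix a number field $k$ and a smooth, projective, geometrically integral curve $C/k$. Infinitely many closed points of the same degree can arise on $C$ in two ways: from a pencil of divisors, or from a family of divisor classes forming a translate of an abelian variety of positive rank. A closed point accounted for by neither construction is called \textbf{isolated}; the precise definition is recalled in Section~\ref{sec:isolated}. When the genus is at least 2, every rational point is isolated. So is every point of degree $e$, whenever $C$ has only finitely many points of that degree. Bourdon, Ejder, Liu, Odumodu, and Viray \cite[Theorem 4.2]{BELOV} deduced from Faltings' work on subvarieties of abelian varieties \cite{Faltings} that $C$ has finitely many isolated points in all. Their theorem is the form which the Mordell conjecture takes for points of arbitrary degree (see also the survey \cite{VV}), and it raises the same uniformity question. Is the number of isolated points bounded in terms of the genus of $C$ and the degree of $k$?

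For rational points, Caporaso, Harris, and Mazur \cite{CHM} obtained a bound depending on the genus and on $k$ from the weak Bombieri--Lang conjecture, which we use in the following form.

\begin{BL}
If $Y$ is a variety of general type and positive dimension over a number field $k$, then $Y(k)$ is not Zariski dense in $Y$.
\end{BL}

Pacelli \cite{Pacelli} replaced the dependence on $k$ by a dependence on $[k:\Q]$. Abramovich and Voloch \cite{AV,Abramovich} extended these results to families of varieties all of whose subvarieties are of general type. This covers the points of degree $e$ on $C$ when the symmetric power $C^{(e)}$ has that property, which is never the case for all $e$ at once. Without any conjecture, the uniform Mordell--Lang theorem of Gao, Ge, and K\"uhne \cite{GGK} gives bounds that grow with the Mordell--Weil rank; see \cite{Ge} for quadratic points. We treat all degrees and all curves together, with no dependence on the rank.

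\begin{theorem}\label{UpperThm}
Assume Conjecture BL. For all integers $g\geq 0$ and $d\geq 1$ there is a constant $N(g,d)$ such that every curve of genus $g$ over a number field of degree at most $d$ has at most $N(g,d)$ isolated points.
\end{theorem}

We stress that this answer is conditional, and that the constant is not effective. As reported in \cite[\S1.4]{Turcas}, a proof of Conjecture BL was announced by Alp\"oge in December 2026. We do not rely on the announcement.

There are two obstacles beyond the case of rational points. First, the varieties of effective divisor classes on $C$ may contain translates of abelian varieties, so their rational points cannot simply be counted. We run the argument of \cite{CHM} alternately with Ueno's fibration, and cover these points by a bounded number of cosets. Second, a coset of an abelian variety of rank zero can contribute one isolated point for each of its torsion points, so torsion must be bounded in every dimension. Here we follow an idea of Turcas \cite{Turcas}, who deduced Serre uniformity for elliptic curves from Conjecture BL by producing many points over a single field on a Siegel modular threefold. We produce such points from a gap in the successive minima of an endomorphism ring, and then apply a theorem of R\'emond \cite{Remond}.

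One may also ask how large $N(g,d)$ has to be. The constructions of curves with many rational points described in \cite{CHM2} give a number of points which is linear in $g$. Isolated points can be far more numerous. The next result is unconditional.

\begin{theorem}\label{LowerThm}
For every $g\geq 3$ there is a curve of genus $g$ over $\Q$ with at least $\binom{2g+7}{g-1}=4^{g+o(g)}$ isolated points of degree $g-1$.
\end{theorem}

\subsection{Outline}
Section 2 collects the results we quote and recasts the method of \cite{CHM} in a form suited to induction. In Section 3 we cover the rational points on a subvariety of an abelian variety by a bounded number of cosets. In Section 4 we bound endomorphism rings and torsion. These are combined in Section 5 to give the following uniform version of Faltings' theorem, from which Theorem~\ref{UpperThm} follows.

\begin{proposition}\label{ClosureProp}
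Assume Conjecture BL. Let $S$ be a quasi-projective $\Q$-scheme, let $\cA\to S$ be a projective abelian scheme, let $X\subseteq\cA$ be a closed subscheme, and let $d\geq1$. There is a constant $c$ with the following property. If $[k:\Q]\leq d$ and $s\in S(k)$, then the Zariski closure of $X_s(k)$ is a union of at most $c$ translates $x+B$, where $x\in X_s(k)$ and $B\subseteq \cA_s$ is an abelian subvariety in which $B(k)$ is dense.
\end{proposition}

In particular, $\#X_s(k)\leq c$ whenever $X_s(k)$ is finite. This gives a conditional answer to a question of Poonen \cite{Poonen} for such families. Theorem~\ref{LowerThm} is proved in Section 6, independently of Sections 3--5.

\section{Background}
\subsection{Conventions}
Schemes are separated and of finite type over a field of characteristic 0. A variety is a geometrically integral scheme, and a curve is a smooth projective variety of dimension 1. A variety is of general type if a smooth projective model of it is. We count a point as being of general type.

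Homomorphisms, polarizations, and abelian subvarieties are defined over the ground field. A \textbf{coset} in an abelian variety $A/k$ is a subvariety $x+B$, where $x\in A(k)$ and $B$ is an abelian subvariety. Inclusions of cosets in other schemes are meant set-theoretically.

\subsection{Isolated Points}\label{sec:isolated}
Let $C/k$ be a curve of genus $g$. For $e\geq1$, write $\phi_e\colon C^{(e)}\to\Pic^e_C$ for the map sending an effective divisor to its class, and $W_e$ for its image. A closed point $x$ of degree $e$ defines an element of $C^{(e)}(k)$. Following \cite{BELOV}, we call $x$
\begin{itemize}
\item \textbf{$\PP^1$-parameterized} if $\phi_e(x)=\phi_e(x')$ for some $x'\neq x$ in $C^{(e)}(k)$;
\item \textbf{AV-parameterized} if $\phi_e(x)+B\subseteq W_e$ for some abelian subvariety $B\subseteq\Jac(C)$ of positive rank;
\item \textbf{isolated} if it is neither.
\end{itemize}
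Thus $x$ is $\PP^1$-parameterized exactly when $h^0(x)\geq2$. By Riemann--Roch, an isolated point has degree at most $g$.

\subsection{Varieties of General Type}
We need four geometric results.

\begin{theorem}[Abramovich {\cite[Theorem 0.1]{Abramovich}}]\label{AbrThm}
Let $Y\to T$ be a flat surjective morphism of varieties over $\overline{\Q}$ with geometrically integral fibers. Suppose the generic fiber is of general type and of positive dimension. Then some fibered power $Y\times_T\dots\times_TY$ admits a dominant rational map to a variety of general type and positive dimension.
\end{theorem}

The theorem is stated in \cite{Abramovich} for smooth families over $\C$. Its conclusion is birational, and it descends to $\overline{\Q}$ by specialization.

\begin{theorem}[Ueno {\cite[Theorem 10.9]{Ueno}}]\label{UenoThm}
A closed subvariety of an abelian variety is of general type if its stabilizer is finite.
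\end{theorem}

\begin{theorem}[Viehweg \cite{Viehweg}]\label{ViehwegThm}
Let $Z\to Z'$ be a surjective morphism of smooth projective complex varieties with connected fibers. If $Z'$ and the general fiber are of general type, then so is $Z$.
\end{theorem}

For $n\geq3$, let $\cM_{g,n}$ be the moduli scheme over $\Q$ of principally polarized abelian varieties of dimension $g$ with a basis of the $n$-torsion. It is quasi-projective, and each component of $(\cM_{g,n})_\C$ is the quotient of Siegel space by the principal congruence subgroup of level $n$.

\begin{theorem}[Brunebarbe \cite{Brunebarbe}; see also {\cite[Theorem 2.1]{Turcas}}]\label{BruThm}
If $n>12g$, then every subvariety of $(\cM_{g,n})_\C$ is of general type.
\end{theorem}

\subsection{Homomorphisms of Abelian Varieties}
Let $(A,\lambda)$ and $(B,\mu)$ be principally polarized abelian varieties over a number field. For $\varphi\in\Hom(A,B)$, set
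\[
\varphi^\dagger=\lambda^{-1}\varphi^\vee\mu\in\Hom(B,A),\qquad q(\varphi)=\operatorname{Tr}\big(\varphi^\dagger\varphi\mid H_1(A(\C),\Q)\big).
\]
Then $q$ is an integer-valued, positive definite quadratic form. It is the square of the Hilbert--Schmidt norm attached to the two Riemann forms. Hence on $\End(A)$ we have $q(1)=2\dim A$ and $q(xy)\leq q(x)q(y)$. For fixed $A$, the isometry class of $(\Hom(A,B),q)$ depends only on the isomorphism class of $(B,\mu)$.

Given a lattice $\Lambda$ with a positive definite form $q$ and a real number $t$, we define
\[
\Lambda(t)=\Lambda\cap\operatorname{span}_\Q\{v\in\Lambda: q(v)\leq t\}.
\]
The quotient $\Lambda/\Lambda(t)$ is torsion-free. We write $\det\Lambda$ for the Gram determinant of $\Lambda$.

The passage from endomorphisms to torsion is provided by the next theorem, whose hypothesis is known as Coleman's conjecture.

\begin{theorem}[R\'emond {\cite[Th\'eor\`eme 1.1]{Remond}}; see also \cite{OSZ}]\label{RemondThm}
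Suppose that for all $g$ and $d$, only finitely many isomorphism classes of rings occur as $\End(A)$ with $A$ an abelian variety of dimension $g$ over a number field $k$ of degree at most $d$. Then $\#A(k)_{\mathrm{tors}}$ is bounded in terms of $\dim A$ and $[k:\Q]$.
\end{theorem}

\subsection{Weil Restriction}\label{sec:weil}
As in \cite{Poonen}, we pass from $\Q$ to fields of degree $d$ by restricting scalars in a family. Let $P_d\subset\mathbb{A}^d_\Q$ be the space of monic separable polynomials of degree $d$, and let $P_d'\to P_d$ be the finite \'etale cover obtained by adjoining a root of the universal polynomial. For a quasi-projective $\Q$-scheme $X$, put
\[
\Res_dX=\Res_{P_d'/P_d}(X\times P_d');
\]
see \cite[\S7.6]{BLR}. If $k=\Q[z]/(f)$ is a number field of degree $d$, then the fiber of $\Res_dX$ above $f\in P_d(\Q)$ is $\Res_{k/\Q}X_k$, whose set of rational points is $X(k)$. \'Etale locally on $P_d$, the functor $\Res_d$ is the $d$-th power functor. It therefore preserves closed immersions and abelian schemes.

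\subsection{Prior work of Caporaso, Harris, and Mazur}
The results of this subsection are in essence those of \cite{CHM} and \cite{AV}. We give proofs because we need to apply the method to one fiber dimension at a time.

A \textbf{family} is a morphism $X\to S$ of $\Q$-schemes. A \textbf{subfamily} of it consists of a morphism $T\to S$ and a closed subscheme $Y\subseteq X\times_ST$, viewed as a family over $T$. Finitely many subfamilies $Y_i\to T_i$ \textbf{cover} $X\to S$ if there is a constant $c$ such that, for every $s\in S(\Q)$, the set $X_s(\Q)$ lies in a union of at most $c$ fibers $(Y_i)_t$ with $t\in T_i(\Q)$ above $s$. We call $Y\to T$ \textbf{good} if $T$ is a smooth variety and $Y\to T$ is flat and surjective with geometrically integral fibers.

\begin{lemma}\label{GoodLemma}
Every family is covered by good subfamilies.
\end{lemma}

\begin{proof}
By Noetherian induction on $X$, we may assume that $X$ is integral and that the lemma holds for its proper closed subschemes. We may also assume that $S$ is integral and $X\to S$ is dominant. Let $F$ be the algebraic closure of $\Q(S)$ in $\Q(X)$. Choose an integral scheme $T$, quasi-finite over $S$, with function field $F$, and a dense open $U\subseteq X$ on which the rational map $X\dashrightarrow T$ is defined. Let $Y$ be the closure of the graph of $U\to T$ in $X\times_ST$. The generic fiber of $Y\to T$ is geometrically integral, because $F$ is algebraically closed in $\Q(X)$. After shrinking $T$ and $U$, the scheme $T$ is smooth and $Y\to T$ is flat and surjective with geometrically integral fibers.

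Each point of $U_s(\Q)$ lies in $Y_t$, where $t$ is its image in $T(\Q)$. The number of points of $T$ above $s$ is bounded. If $T(\Q)$ is nonempty, then $T$ is geometrically integral and $Y\to T$ is good. Otherwise $U(\Q)$ is empty. The complement of $U$ is handled by the induction hypothesis.
\end{proof}

\begin{lemma}\label{CHMLemma}
Assume Conjecture BL. Let $Y\to T$ be a good family whose generic fiber is of general type and of dimension $m>0$. Over some dense open subset of $T$, the family is covered by subfamilies whose fibers have dimension less than $m$.
\end{lemma}

\begin{proof}
Write $Y^j$ for the $j$-th fibered power over $T$, with $Y^0=T$. Each $Y^j$ is a variety. By Theorem~\ref{AbrThm}, some $Y^n$ dominates a variety of general type and positive dimension over a number field. By Conjecture BL there is a dense open $V_n\subseteq Y^n$ with $V_n(\Q)=\emptyset$. For $j=n-1,\dots,0$, let $V_j\subseteq Y^j$ be the image of $V_{j+1}$ under the projection forgetting the last factor. This is a dense open subset, by flatness. Let $Z_j\subseteq Y\times_TV_j$ be the complement of $V_{j+1}$. The fibers of $Z_j\to V_j$ are proper closed subsets of fibers of $Y\to T$, so they have dimension less than $m$.

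Let $t\in V_0(\Q)$, and take $j$ maximal such that some $u\in V_j(\Q)$ lies above $t$. Then $j<n$. By maximality, no $y\in Y_t(\Q)$ has $(u,y)\in V_{j+1}$. Thus $Y_t(\Q)\subseteq (Z_j)_u$.
\end{proof}

We will twice prove a uniform statement about the sets $X_s(\Q)$ by induction on the largest dimension of a fiber. In such a proof, Lemma~\ref{GoodLemma} lets us assume the family is good. It is then enough to treat a dense open subset of the base. Indeed, the complement is a finite union of smooth connected locally closed subschemes of smaller dimension. Each of these either has no rational points or is again the base of a good family, so a second induction, on the dimension of the base, applies.

\begin{corollary}\label{SiegelCor}
Assume Conjecture BL, and let $n>12g$. Then $\#\cM_{g,n}(L)$ is bounded in terms of $g$, $n$, and $[L:\Q]$.
\end{corollary}

\begin{proof}
Let $\cM=\cM_{g,n}$ and $d=[L:\Q]$. We first show, by induction on $d$, that every subvariety $Z$ of $\cM_\C^d$ is of general type. The image of $Z$ in the first factor is of general type by Theorem~\ref{BruThm}. On smooth projective models, the base of the Stein factorization of this projection is generically finite over that image, so it is of general type as well. The general fiber is birational to a subvariety of $\cM_\C^{d-1}$. The claim now follows from Theorem~\ref{ViehwegThm}.

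Consequently, the generic fiber of every good subfamily of $\Res_d\cM\to P_d$ is of general type. A good family of relative dimension 0 has one point in each fiber. By Lemma~\ref{CHMLemma} and the induction just described, every subfamily has a bounded number of rational points in each fiber. Since $\cM(L)$ is the set of rational points of a fiber of $\Res_d\cM\to P_d$, we are done.
\end{proof}

\section{Covering rational points by cosets}

\begin{proposition}\label{CosetProp}
Assume Conjecture BL. Let $\cA\to S$ be an abelian scheme over a $\Q$-scheme, and let $X\subseteq\cA$ be a closed subscheme. There is a constant $c$ such that for every $s\in S(\Q)$, the set $X_s(\Q)$ lies in a union of at most $c$ cosets contained in $X_s$.
\end{proposition}

\begin{proof}
We argue by induction on the largest fiber dimension $m$ of $X\to S$, for all $S$ and $\cA$ at once. A subfamily $Y\to T$ is closed in the abelian scheme $\cA\times_ST$, and the conclusion holds for $X\to S$ if it holds for each member of a cover. So we may assume that $X\to S$ is good, and we are free to shrink $S$. If $m=0$, each fiber is a rational point, which is a coset. Suppose $m>0$, and let $\eta$ be the generic point of $S$. There are two cases.
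\begin{itemize}
\item The variety $X_\eta$ is of general type. By Lemma~\ref{CHMLemma}, after shrinking $S$ the family is covered by subfamilies of smaller fiber dimension, and the induction hypothesis applies to them.

\item The variety $X_\eta$ is not of general type. By Theorem~\ref{UenoThm}, the identity component $B$ of its stabilizer is a nonzero abelian subvariety of $\cA_\eta$, and $X_\eta$ is the preimage of a closed subvariety of $\cA_\eta/B$. We spread this out. After shrinking $S$, there are an abelian scheme $\cA'\to S$, a smooth surjective homomorphism $\pi\colon\cA\to\cA'$ with geometrically connected fibers of positive dimension, and a closed subscheme $X'\subseteq\cA'$ with $X=\pi^{-1}(X')$. The fibers of $X'$ have dimension less than $m$. By induction, $X'_s(\Q)$ lies in a bounded number of cosets $x'+B'\subseteq X'_s$. Every point of $X_s(\Q)$ lies in the preimage of one of them. If such a preimage contains a rational point $x$, then it equals $x+\pi^{-1}(B')$. This is a coset, because $\pi^{-1}(B')$ is connected, and it is contained in $X_s$. \qedhere
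\end{itemize}
\end{proof}

\begin{corollary}\label{CosetCor}
Assume Conjecture BL, and let $X\subseteq\cA\to S$ and $d$ be as in Proposition~\ref{ClosureProp}. There is a constant $c$ such that for $[k:\Q]\leq d$ and $s\in S(k)$, the set $X_s(k)$ lies in a union of at most $c$ cosets contained in $X_s$.
\end{corollary}

\begin{proof}
It suffices to treat fields of degree exactly $d$. Apply Proposition~\ref{CosetProp} to the closed subscheme $\Res_dX$ of the abelian scheme $\Res_d\cA\to\Res_dS$. A presentation $k=\Q[z]/(f)$ and the point $s$ determine a rational point of $\Res_dS$. The fibers above it are $\Res_{k/\Q}X_s\subseteq\Res_{k/\Q}\cA_s$. Hence $X_s(k)=(\Res_{k/\Q}X_s)(\Q)$ lies in a bounded number of cosets $x+B\subseteq\Res_{k/\Q}X_s$.

The canonical homomorphism $p\colon(\Res_{k/\Q}\cA_s)_k\to\cA_s$ maps $(\Res_{k/\Q}X_s)_k$ into $X_s$, and it induces the identification of $(\Res_{k/\Q}\cA_s)(\Q)$ with $\cA_s(k)$. So the cosets $p(x)+p(B_k)$ have the required property.
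\end{proof}

\section{Endomorphisms and torsion}
A single coset $x+B$ with $B(k)$ finite contributes $\#B(k)$ components to the closure of $X_s(k)$. In this section we bound that number.

\subsection{Abelian varieties from a gap}
The following proposition is unconditional. Its construction glues abelian varieties along their $\ell$-torsion, as Frey and Kani \cite{FK} and Turcas \cite[\S4]{Turcas} do for elliptic curves. Here $\ell$ is an auxiliary prime which we allow to vary.

\begin{proposition}\label{GapProp}
Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g\geq1$ over a number field $L$, and let $R=\End(A)$. Suppose $t\geq 2g$ and $w\geq1$ satisfy
\[
R(t)=R(w^2t)\neq R.
\]
Then for each prime $\ell\leq w$ with $\ell\equiv1\pmod 4$ there are a principally polarized abelian variety $B_\ell/L$ and an isogeny $A^4\to B_\ell$ of $\ell$-power degree, such that the $B_\ell$ are pairwise non-isomorphic as polarized abelian varieties over $L$.
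\end{proposition}

\begin{proof}
Let $R_0=R(t)$, and let $\rho$ be its rank. Note that $1\in R_0$ and $R_0\cap\ell R=\ell R_0$. Since $R/R_0$ is free and nonzero, we may choose $x\in R$ outside $R_0+\ell R$. Choose integers $i$ and $h$ with $i^2\equiv-1$ and $2h\equiv 1\pmod\ell$. Give the powers of $A$ their product polarizations, again denoted $\lambda$, and define $M\colon A^2\to A^4$ and $M'\colon A^4\to A^2$ by
\[
M=\begin{bmatrix}1&x\\ i&-ix\\ -x^\dagger&1\\ ix^\dagger&i\end{bmatrix},\qquad
M'=h\begin{bmatrix}1&-i&0&0\\0&0&1&-i\end{bmatrix}.
\]
Multiplying out, we find
\[
M^\dagger M=(1+i^2)\begin{bmatrix}1+xx^\dagger&0\\0&1+x^\dagger x\end{bmatrix}\equiv0
\qquad\text{and}\qquad M'M\equiv 1\pmod\ell.
\]
Therefore $H=M(A^2[\ell])$ is isotropic for the Weil pairing on $A^4[\ell]$ and has order $\ell^{4g}$. It is thus a maximal isotropic subgroup, and it is defined over $L$. Let $\pi\colon A^4\to B_\ell=A^4/H$ be the quotient. The polarization $\ell\lambda$ is the pullback of a principal polarization on $B_\ell$ by \cite[Proposition 16.8]{Milne}. With this polarization, $\pi^\dagger\pi=\ell$ and $\pi\pi^\dagger=\ell$. We will recover $\ell$ from the lattice $\Hom(A,B_\ell)$.

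The map $\varphi\mapsto\pi^\dagger\varphi$ embeds $\Hom(A,B_\ell)$ in $\Hom(A,A^4)=R^4$, and $q(\pi^\dagger\varphi)=\ell q(\varphi)$. An element $y\in R^4$ is in the image if and only if $\pi y$ is divisible by $\ell$, that is, if and only if $y(A[\ell])\subseteq H$. Now $H$ is the set of points of $A^4[\ell]$ fixed by $MM'$. So $\Hom(A,B_\ell)$ is isometric to
\[
\Lambda=\{y\in R^4: y\equiv MM'y \bmod \ell R^4\},\quad\text{with the form}\quad \frac1\ell\big(q(y_1)+\dots+q(y_4)\big).
\]

We claim that $\Lambda(wt)=\Lambda\cap R_0^4$. If this form takes a value at most $wt$ at $y\in\Lambda$, then each coordinate satisfies $q(y_j)\leq\ell wt\leq w^2t$, so $y\in R_0^4$. Conversely, suppose $r\in R$ has $q(r)\leq t$. A vector with one coordinate $\ell r$ and the others zero belongs to $\Lambda$, and the form takes the value $\ell q(r)\leq wt$ on it. Such vectors span $R_0^4\otimes\Q$, which proves the claim.

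The lattice $\Lambda(wt)$ contains $\ell R_0^4$. Since $M'$ has integer entries, it induces a map
\[
\Lambda(wt)/\ell R_0^4\longrightarrow(R_0/\ell R_0)^2.
\]
This map is injective, because $M'y\equiv0$ forces $y\in\ell R^4\cap R_0^4=\ell R_0^4$. It does not take the value $(0,1)$. Indeed, a preimage $y$ would be congruent to the second column of $M$, giving $x\equiv y_1\pmod{\ell R}$ with $y_1\in R_0$, contrary to the choice of $x$. So the image has dimension $2\rho-a$ over $\mathbb{F}_\ell$ for some $a\geq1$, and $\Lambda(wt)$ has index $\ell^{2\rho+a}$ in $R_0^4$. Taking account of the factor $1/\ell$ in the form, we obtain
\[
\det\big(\Hom(A,B_\ell)(wt)\big)=\ell^{-4\rho}\cdot\ell^{2(2\rho+a)}\cdot(\det R_0)^4=\ell^{2a}(\det R_0)^4.
\]
The left side depends only on the isomorphism class of the polarized variety $B_\ell$. The right side determines $\ell$, since $R_0$ does not depend on $\ell$ and $a\geq1$.
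\end{proof}

\subsection{Bounding torsion}

\begin{corollary}\label{TorsionCor}
Assume Conjecture BL. There are constants $\tau(g,d)$ such that $\#A(k)_{\mathrm{tors}}\leq\tau(g,d)$ for every abelian variety $A$ of dimension at most $g$ over a number field $k$ of degree at most $d$.
\end{corollary}

\begin{proof}
We verify the hypothesis of Theorem~\ref{RemondThm}. Let $A/k$ have dimension $g\geq1$, with $[k:\Q]\leq d$. Below, ``bounded'' means bounded in terms of $g$ and $d$.

Suppose first that $A$ is principally polarized. Let $n$ be the least power of 2 exceeding $48g$. The field $L=k(A[n])$ has bounded degree. By Corollary~\ref{SiegelCor}, there is a $w$ depending only on $g$ and $d$ such that the number of primes $\ell\leq w$ with $\ell\equiv1\pmod 4$ exceeds $\#\cM_{4g,n}(L)$. Let $R=\End(A_L)$, and suppose $R(t)=R(w^2t)\neq R$ for some $t\geq2g$. The varieties $B_\ell$ of Proposition~\ref{GapProp} are quotients of $A_L^4$ by subgroups of odd order, so all their $n$-torsion is rational over $L$. They give distinct points of $\cM_{4g,n}(L)$, contradicting the choice of $w$.

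Thus for every $t\geq2g$, either $R(t)=R$ or the rank of $R(w^2t)$ exceeds that of $R(t)$. As $R$ has rank at most $4g^2$, it follows that $R=R(2g\,w^{8g^2})$. The group $\Gal(L/k)$ has bounded order and acts on $R$ by isometries, with fixed ring $\End(A)$. Summing over this group, we see that $\End(A)\otimes\Q$ is spanned by elements of $\End(A)$ of bounded length. A lattice with bounded rank and bounded successive minima has a basis of bounded length. Because $q$ is integer-valued, there are finitely many possible Gram matrices for such a basis. The inequality $q(xy)\leq q(x)q(y)$ then leaves finitely many possible multiplication tables. Hence finitely many rings occur as $\End(A)$.

Now let $A$ be arbitrary. By Zarhin's trick \cite[Remark 16.12]{Milne}, the variety $Z=(A\times A^\vee)^4$ has a principal polarization over $k$. So $O=\End(Z)$ belongs to a finite list of orders in semisimple $\Q$-algebras. If $\varepsilon\in O$ is the projection onto a factor $A$, then $\End(A)\cong\varepsilon O\varepsilon$ is the endomorphism ring of the right $O$-lattice $\varepsilon O$. This lattice has bounded rank. By the Jordan--Zassenhaus theorem \cite[Theorem 26.4]{Reiner}, it lies in one of finitely many isomorphism classes.
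\end{proof}

\section{Proof of Theorem \ref{UpperThm}}
We begin with the proposition stated in the introduction.

\begin{proof}[Proof of Proposition \ref{ClosureProp}]
Let $g$ bound the dimensions of the fibers of $\cA\to S$. By Corollary~\ref{CosetCor}, the set $X_s(k)$ is a union of a bounded number of sets $x+B(k)$. The Zariski closure $G$ of $B(k)$ is an algebraic subgroup of $B$. Its identity component $G^0$ is an abelian subvariety in which $G^0(k)$ is dense. Every geometric component of $G$ contains a point of $B(k)$, so $G/G^0$ is a finite group of $k$-rational points on $B/G^0$. By Corollary~\ref{TorsionCor}, it has order at most $\tau(g,d)$. Thus the closure of $x+B(k)$ is a union of at most $\tau(g,d)$ cosets of $G^0$.
\end{proof}

We now prove Theorem~\ref{UpperThm}. Let $C/k$ have genus $g$, with $[k:\Q]\leq d$. Recall that its isolated points have degree at most $g$, so there are none if $g=0$. If $g=1$ and there is an isolated point, then $C$ is an elliptic curve of rank zero, and $\#C(k)\leq\tau(1,d)$. We may therefore assume $g\geq2$, and it suffices to bound the number of isolated points of each degree $e\leq g$.

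Let $H_g$ be the quasi-projective $\Q$-scheme parameterizing tricanonically embedded curves of genus $g$, with universal curve $\cC\to H_g$. Our curve $C$ is the fiber above some point of $H_g(k)$. Let $S=\cC^{(e)}$ be the relative symmetric power, and let $\cA\to S$ be the pullback of the relative Jacobian of $\cC$. Let $X\subseteq\cA$ be the image of the proper morphism
\[
\cC^{(e)}\times_{H_g}S\longrightarrow\cA,\qquad(D,D_0)\longmapsto[D-D_0].
\]
These data depend only on $g$ and $e$. Let $c$ be the constant which Proposition~\ref{ClosureProp} attaches to them and to $d$.

Suppose $C$ has an isolated point $x_0$ of degree $e$. The pair $(C,x_0)$ gives a point $s\in S(k)$, and as a set $X_s=W_e-\phi_e(x_0)$. Let $x$ be any isolated point of degree $e$. Then $[x-x_0]$ belongs to $X_s(k)$, so it lies in one of at most $c$ cosets $y+B\subseteq X_s$ with $B(k)$ dense in $B$. For this coset we have $\phi_e(x)+B\subseteq W_e$. If $B$ were nonzero, it would have positive rank, and $x$ would be AV-parameterized. Hence $B=0$ and $[x-x_0]=y$. Distinct isolated points have distinct classes, since they are not $\PP^1$-parameterized. So there are at most $c$ isolated points of degree $e$. \qed

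\begin{corollary}
Assume Conjecture BL, and let $C$ be a curve of genus $g$ over a number field of degree at most $d$. Let $\mathcal{E}$ be the set of integers $e$ for which $C$ has finitely many points of degree $e$. Then $C$ has at most $N(g,d)$ closed points with degree in $\mathcal{E}$.
\end{corollary}

\begin{proof}
All of these points are isolated by \cite[Theorem 4.2]{BELOV}.
\end{proof}

Some control of torsion is unavoidable in any proof of Theorem~\ref{UpperThm}. Suppose $C$ has a rational point $P$ and $\Jac(C)(k)$ is finite. Write each element of $\Jac(C)(k)$ as $[D-\deg(D)P]$, with $D$ effective of least possible degree. Then $\deg D\leq g$ and $h^0(D)=1$, so $D$ is a sum of at most $g$ isolated points. The conclusion of the theorem therefore implies $\#\Jac(C)(k)\leq(N(g,d)+1)^g$.

\section{Proof of Theorem \ref{LowerThm}}
We will take a curve with $r=2g+7$ rational points in general position, and use the divisors residual to $g-1$ of these points in the canonical system.

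If $g$ is even, let $\Sigma=\PP^1\times\PP^1$, and consider the curves of bidegree $(3,(g+2)/2)$. If $g$ is odd, let $\Sigma$ be the blow-up of $\PP^2$ at a rational point, and consider the system given by plane curves of degree $(g+5)/2$ with multiplicity $(g-1)/2$ at that point. In both cases we have a very ample complete linear system of dimension $r$ on $\Sigma$. Its smooth members have genus $g$ and a map of degree 3 to $\PP^1$. As $g\geq3$, they are not hyperelliptic, by the Castelnuovo--Severi inequality.

Let $V$ be the variety of smooth members. Let $I$ be the variety of tuples $(C,P_1,\dots,P_r)$ with $C\in V$ and $P_j\in C$. The linear system cuts out on $C$ a series of projective dimension $r-1$, so $r$ general points of $C$ lie on no other member. Thus $I\to\Sigma^r$ is generically injective. Both varieties have dimension $2r$, so $I$ is rational over $\Q$.

Let $(C,P_1,\dots,P_r)$ now denote the generic tuple, over the field $F=\Q(I)$. For $J\subset\{1,\dots,r\}$ of size $g-1$, put $D_J=\sum_{j\in J}P_j$. Since the points are generic, $h^0(D_J)=1$. By Riemann--Roch, there is a unique effective divisor $E_J$ linearly equivalent to $K_C-D_J$. It has degree $g-1$, and $h^0(E_J)=1$. The $E_J$ are distinct, because the $D_J$ are pairwise inequivalent. We need two further facts.
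\begin{itemize}
\item Each $E_J$ is a single closed point over $F$. Embed the generic member of $V$ canonically in $\PP^{g-1}$. The geometric monodromy group of its general hyperplane section is the full symmetric group on $2g-2$ points \cite[Chapter III, \S1]{ACGH}. So the stabilizer of $g-1$ of these points is transitive on the remaining ones. The points $P_j$ with $j\in J$ span a generic hyperplane, whose section is $D_J+E_J$. Hence $E_J$ is reduced and irreducible over $\Q(V)(P_j:j\in J)$. This field is algebraically closed in $F$, so $E_J$ remains irreducible over $F$.

\item For some prime $\ell$, the Galois module $\Jac(C)[\ell]$ over $F$ is irreducible. Since $H^1(\Sigma(\C),\Q)=0$, the first cohomology of a smooth member is spanned by vanishing cycles. The monodromy action of $\pi_1(V(\C))$ on it is therefore absolutely irreducible \cite[Corollaire 5.5]{Deligne}. By Burnside's theorem, the monodromy matrices span a subring of finite index in $M_{2g}(\Z)$, so the action is irreducible modulo every large prime $\ell$. This gives irreducibility over $\Q(V)$, and hence over $F$, in which $\Q(V)$ is algebraically closed.
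\end{itemize}

Choose a dense open $I^0\subseteq I$ over which the $E_J$ extend to finite \'etale relative divisors that are distinct and have $h^0=1$ in every fiber. Let $I'\to I^0$ be a connected finite \'etale Galois cover which splits every $E_J$ and the $\ell$-torsion of the relative Jacobian. As $I$ is rational, Hilbert's irreducibility theorem provides a point $u\in I^0(\Q)$ with connected fiber in $I'$. On the corresponding curve $C_u/\Q$, the $E_J$ specialize to $\binom{2g+7}{g-1}$ distinct closed points of degree $g-1$, none of which is $\PP^1$-parameterized. Moreover $\Jac(C_u)[\ell]$ is irreducible, so the only nonzero abelian subvariety of $\Jac(C_u)$ over $\Q$ is $\Jac(C_u)$ itself. No translate of it fits inside $W_{g-1}$, which has dimension $g-1$. Hence none of these points is AV-parameterized, and all of them are isolated. \qed

\end{document}
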